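\documentclass{amsart}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{hyperref}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\Cp}{\bb{C}_p}
\newcommand{\Qb}{\overline{\bb{Q}}}
\newcommand{\A}{\mc{A}}
\newcommand{\T}{\mc{T}}
\newcommand{\OO}{\mc{O}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ee}{\mathbf{e}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diag}{diag}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\numberwithin{equation}{section}

\begin{document}

\subjclass[2020]{11J61, 11J70, 41A21, 12H25}
\title[Roth and Lagrange theorems for exponentials]{Roth's theorem without epsilon and Lagrange's theorem for exponentials of abelian integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
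It is shown that if the exponential of an abelian integral over $\Qb$ is transcendental, then the partial quotients of its continued fraction have bounded, and in fact eventually periodic, degrees. The same holds for its fractional linear transforms with algebraic functions as coefficients. For these functions this removes the epsilon from the functional Roth theorem of Chudnovsky/Chudnovsky and Osgood, and gives the analogue of Zannier's periodicity theorem for square roots of polynomials. Exponentials of distinct algebraic power series without constant term are shown to form a perfect system up to a bounded error. Finally, for linear differential systems on a curve whose $p$-curvatures have distinct eigenvalues, the error term in the zero estimate is proved to be eventually periodic, outside finitely many expansion points and finitely many hyperplanes of solutions.
\end{abstract}

\maketitle
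\tableofcontents

\section{Introduction}
The approximation of solutions of differential equations by rational functions has been studied systematically since the work of Kolchin \cite{Ko} and Shidlovskii \cite{Sh}. Let $f_1,\cdots,f_m$ be power series, linearly independent over $\bb{C}(x)$. By linear algebra there are polynomials $P_j$ of degree less than $n$, not all zero, for which $\sum P_jf_j$ vanishes to order at least $mn-1$ at the origin. If each $f_j$ satisfies a linear differential equation over $\bb{C}(x)$, then a theorem of Chudnovsky/Chudnovsky \cite{CC1} and Osgood \cite{O} bounds the order by $(m+\epsilon)n+O_\epsilon(1)$. This is the functional form of the theorems of Roth and Schmidt, and it is a long-standing problem whether $\epsilon$ can be dropped. For the pair $(1,f)$ the problem asks whether the partial quotients of the continued fraction of $f$ have bounded degree; for algebraic $f$ this is the Gonchar--Chudnovsky conjecture, proved for branch points in general position in \cite{AY}.

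The main algebraic source of positive answers is Shidlovskii's lemma (see \cite{Sh,BB}). It gives $\epsilon=0$ when the $f_j$ span a $\bb{C}(x)$-space that is closed under differentiation, and in the same way solutions of Riccati equations over $\bb{C}(x)$ have bounded partial quotients \cite{Ko,Sc}. The proof compares the order of a Wronskian with its degree. It depends on the coefficients being \emph{rational}: if they lie in an extension of $\bb{C}(x)$ of degree $e$, the same count yields only $emn+O(1)$. Thus it misses a function as simple as $\exp(\sqrt{1+x}-1)$.

A finer question comes from Zannier's analogue of Lagrange's theorem \cite[Thm 1.1]{Z}: for the square root of a polynomial, the degrees of the partial quotients are eventually \emph{periodic}. Zannier asks whether this persists for other algebraic functions, and points out the link with the strong form of Roth's theorem. His proof applies a Skolem--Mahler--Lech theorem in a generalized Jacobian, and is tied to quadratic functions. Beyond these, to our knowledge, the literature establishes periodicity only where the continued fraction can be written down (as in \cite{Ba}), or where positivity or a congruence keeps all the relevant Hankel determinants from vanishing.

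In this paper we answer both questions for exponentials of abelian integrals. Let $E\in\Qb[[x]]$ be transcendental with $E'/E$ algebraic, and let $a,b,c,d\in\Qb((x))$ be algebraic with $ad\neq bc$. Theorem \ref{thm:main} states that the degrees of the partial quotients of
$$f=\frac{aE+b}{cE+d}$$
are eventually periodic, and in particular bounded. There is no hypothesis on the degrees of the algebraic functions or on their branch points. The same conclusion holds for $E=\exp\alpha$ whenever the coefficients of $\alpha\neq0$ and of $a,b,c,d$ lie in a finitely generated ring, so that no differential equation over $\bb{C}(x)$ is needed. For any number of such exponentials we prove the zero estimate with $\epsilon=0$, for unequal degrees and several points at once (Theorem \ref{thm:perfect}). We then treat systems of arbitrary rank on a curve (Theorem \ref{thm:systems}). In particular, if a Riccati equation with algebraic coefficients has an irregular singularity or an irrational exponent, then at all but finitely many points, all but at most two of its solutions have eventually periodic degrees (Corollary \ref{cor:riccati}).

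The proofs take place at a single prime $p$. The zeros of the Wronskian are counted in a $p$-adic disk instead of on the whole curve, which is why the degree $e$ disappears. Periodicity is obtained by Skolem's method \cite{Sk}: the approximants lie in a free module with an explicit basis, and this basis varies $p$-adic analytically with $n$. Both arguments require some $p$-curvature to be non-nilpotent. Consequently we prove nothing about algebraic functions themselves, and we do not settle the $\epsilon=0$ problem for all solutions of linear differential equations.

We begin in Section \ref{sec:prelim} with notation and the tools to be used. Section \ref{sec:sums} contains the Wronskian estimate. In Section \ref{sec:hermite} we prove a periodicity theorem for $p$-adic perturbations of Hermite's exponential system. It is applied to equations of rank one in Section \ref{sec:rank1}, and to equations of higher rank in Section \ref{sec:higher}. An Appendix gives examples which explain the hypotheses.

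\section{Preliminaries}\label{sec:prelim}
Let $K$ be a field of characteristic zero. We write $\ord$ for the order at $x=0$ of a Laurent series; the order of a vector is the least order of its components. For a column $y\in K[[x]]^m$ and $n\geq1$, the \textbf{defect} of $y$ is
$$\delta_y(n)=\max\ord(P_1y_1+\cdots+P_my_m)-(mn-1),$$
the maximum being taken over polynomials of degree less than $n$, not all zero. Thus $0\leq\delta_y(n)\leq\infty$, and ``$\epsilon=0$'' means that $\delta_y$ is bounded. For $\omega\in K[[x]]$, we denote by $\int\omega$ the primitive without constant term.

An irrational $f\in K((x))$ has an infinite continued fraction with partial quotients in $K[1/x]$; see \cite{Sc}. Let $0=d_0<d_1<\cdots$ be the degrees in $1/x$ of the denominators of its convergents $P_i/Q_i$. These are the \textbf{normal indices} of $f$. The partial quotients after the first have degrees $d_{i+1}-d_i$, and $\ord(Q_if-P_i)=d_{i+1}$. We recall the standard
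\begin{lem}\label{lem:normal}
An integer $n\geq1$ fails to be a normal index if and only if there is a nonzero $(u_1,u_2)\in K[1/x]^2$ with $\ord u_2\geq1-n$ and $\ord(u_1+u_2f)\geq n+1$.
\end{lem}

\begin{proof}
If $d_i<n<d_{i+1}$, take $(-P_i,Q_i)$. If $n=d_i$ and $(u_1,u_2)$ satisfies the inequalities, then
$$u_1Q_i+u_2P_i=Q_i(u_1+u_2f)-u_2(Q_if-P_i)$$
is a polynomial in $1/x$ of positive order, hence zero. So $Q_i$ divides $u_2$, which has smaller degree, and $u_2=u_1=0$.
\end{proof}

We say that a series in $\bb{C}((x))$ is of \textbf{finite type} if its coefficients lie in a finitely generated subring of $\bb{C}$. By Eisenstein's theorem, every series algebraic over $\bb{C}(x)$ is of finite type. Such series can be made $p$-integral by means of the following result \cite{Ca}.
\begin{thm}[Cassels]\label{thm:cassels}
Let $F$ be a finitely generated extension of $\bb{Q}$, and $S\subset F^\times$ a finite set. For infinitely many primes $p$ there is an embedding $F\rightarrow\bb{Q}_p$ which takes $S$ into $\bb{Z}_p^\times$.\qed
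\end{thm}
Any embedding into $\Cp$ of a finitely generated subfield of $\bb{C}$ extends to a field isomorphism $\bb{C}\cong\Cp$. Orders, defects and normal indices are unchanged by such an isomorphism, and we shall use one without further comment. We write $\OO$ for the ring of integers of $\Cp$, use a bar for reduction modulo its maximal ideal, normalize $|p|=1/p$, and put
$$\varpi=p^{-1/(p-1)}=\lim_{l\rightarrow\infty}|l!|^{1/l}.$$

\subsection{The $p$-curvature}\label{subsec:pcurv}
For a system $y'=Ay$, define $A_1=A$ and $A_{n+1}=A_n'+A_nA$, and let $\nabla u=u'+uA$ for row vectors $u$. In characteristic $p$ we have $(d/dx)^p=0$, and the Leibniz rule gives $\nabla^pu=uA_p$. The matrix $\psi=A_p$ is the \textbf{$p$-curvature}; for a system with integral coefficients in characteristic zero, the term refers to its reduction. In rank one, with $A=\omega=\sum_{j\geq1}\beta_jx^{j-1}\in\OO[[x]]$, Jacobson's formula gives
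\begin{equation}\label{eq:psi}
\psi(\omega)=\bar\omega^p+\bar\omega^{(p-1)}=\sum_{j\geq1}(\bar\beta_j^p-\bar\beta_{jp})x^{p(j-1)}.
\end{equation}
This is additive in $\omega$, and $\psi(\alpha')=(\bar\alpha')^p$ for $\alpha\in\OO[[x]]$.

\begin{lem}\label{lem:eigen}
Suppose $\psi$ has distinct eigenvalues. Then each eigenvalue has derivative zero, and each line of row eigenvectors is stable under $\nabla$.
\end{lem}

\begin{proof}
We may work in the splitting field, which is separable. If $u\psi=\mu u$, then $(\nabla u)(\psi-\mu)=\mu'u$, since $\nabla$ commutes with $\nabla^p$. The image and kernel of $\psi-\mu$ meet trivially, so both sides vanish.
\end{proof}

Now let $X$ be a smooth projective geometrically connected curve over a number field $F$, let $x\in F(X)$ be nonconstant, and let $A\in M_m(F(X))$. For almost all (that is, all but finitely many) primes $\fp$ of $F$ these data have good reduction, and there is a $p$-curvature $\psi_\fp$, where $p$ is the prime below $\fp$.

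\begin{lem}\label{lem:degree}
There is a constant $D$ such that, for almost all $\fp$, the discriminant of the characteristic polynomial of $\psi_\fp$ is either zero or the $p^{th}$ power of a function of degree at most $D$ on the reduced curve.
\end{lem}

\begin{proof}
Choose an effective divisor $Z$ which bounds the poles of $A$, and such that $Z-Z_{\rm red}$ bounds the poles of the vector field $d/dx$. This remains so modulo almost all $\fp$, and by induction the poles of $A_n$ are bounded by $nZ$. The discriminant therefore has degree at most $pm(m-1)\deg Z$. If it is nonzero, then its derivative vanishes by Lemma \ref{lem:eigen}, so it is a $p^{th}$ power. Take $D=m(m-1)\deg Z$.
\end{proof}

Two known theorems supply primes at which the $p$-curvature is nontrivial. The first is Grothendieck's conjecture in rank one (\cite{CC2}; see also \cite{An,Bo}), and the second is \cite[Thm 13.0]{Ka}.
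\begin{thm}[Chudnovsky/Chudnovsky]\label{thm:cc}
Let $F$ be a number field, and let $\omega\in F[[x]]$ be algebraic over $F(x)$. If $\psi(\omega)=0$ modulo almost all primes of $F$, then $\exp\int\omega$ is algebraic over $F(x)$.\qed
\end{thm}

\begin{thm}[Katz]\label{thm:katz}
If $\psi_\fp$ is nilpotent for almost all $\fp$, then the singularities of $y'=Ay$ on $X$ are regular, with rational exponents.\qed
\end{thm}

\subsection{Analytic families of Toeplitz operators}\label{subsec:toeplitz}
Fix $0<\rho<1$. Let $\A$ be the Banach algebra of series $\sum_{i\in\bb{Z}}a_ix^i$ over $\Cp$ with $|a_i|\rho^i\rightarrow0$ as $i\rightarrow\pm\infty$, normed by $\max|a_i|\rho^i$. Let $\A^+$ be the subalgebra of power series. Note that $\OO[[x]]\subset\A^+$, and that $\A^+[1/x]$ is a subring of both $\A$ and $\Cp((x))$. We write $\pi_+$ and $\pi_-$ for the projections onto the terms with $i\geq0$ and $i<0$, respectively.

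Let $\T$ be the algebra of power series in $s$ over $\Cp$ whose coefficients tend to zero, with the Gauss norm. By Strassman's theorem, a nonzero element of $\T$ has finitely many zeros in $\bb{Z}_p$. Define $\A_\T$ and $\A_\T^+$ as above, with coefficients in $\T$. The following is an elementary instance of $p$-adic Fredholm theory (cf.\ \cite{Se}).

\begin{lem}\label{lem:toeplitz}
Let $B\in GL_m(\A_\T)$, and let $L_1,\cdots,L_r$ be linear forms over $\T$ in finitely many Taylor coefficients of a row vector $v$. Then the space
$$V(s)=\{v\in(\A^+)^m\ |\ \pi_+(vB(s))=0,\ L_1(s)v=\cdots=L_r(s)v=0\}$$
has the same finite dimension for all but finitely many $s\in\bb{Z}_p$.
\end{lem}

\begin{proof}
Put $Hv=\pi_+(\pi_-(vB)B^{-1})$. If $\pi_+(vB)=0$, then $v=Hv$. Choose $N$ so large that the part of $B$ with exponents below $-N$ has norm less than $\|B^{-1}\|^{-1}$. For $v$ divisible by $x^N$, only this part contributes to $\pi_-(vB)$, so $H$ has norm less than one on $x^N(\A_\T^+)^m$.

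Let $\Pi$ be the projection onto the terms with exponents at least $N$, and write $v=v_0+v_1$ with $v_1=\Pi v$. The equation $v_1=\Pi H(v_0+v_1)$ has the unique solution
$$v_1=Sv_0,\qquad S=\sum_{j\geq1}(\Pi H)^j.$$
All of this commutes with specializing $s$, which does not increase norms. Hence $V(s)$ is isomorphic to the space of $v_0\in\Cp^{mN}$ for which $v_0+S(s)v_0$ satisfies the equations defining $V(s)$. This is a countable system of linear equations in $mN$ unknowns, with coefficients in $\T$. Its rank at $s$ equals its rank over the fraction field of $\T$, except at zeros of a nonzero minor of maximal size.
\end{proof}

\section{Sums of exponentials}\label{sec:sums}
We first bound the order of a Wronskian by reducing it modulo $p$. For classical exponential polynomials, $p$-adic zero estimates go back to work such as \cite{vdP}.

\begin{prop}\label{prop:wronskian}
Let $\omega_1,\cdots,\omega_m\in\OO[[x]]$ have pairwise distinct $p$-curvatures $\psi_j=\psi(\omega_j)$, and put $E_j=\exp\int\omega_j$. Let $Q_1,\cdots,Q_m\in\OO[[x]]$ have nonzero reductions, and let $c_1,\cdots,c_m\in\Cp$ be not all zero. Then
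$$\ord\sum_jc_jQ_jE_j\leq\sum_j\ord\bar Q_j+\sum_{i<j}\bigl(p+\ord(\psi_i-\psi_j)\bigr).$$
\end{prop}

\begin{proof}
Write $R=\sum c_jQ_jE_j$ and $\theta=x\,d/dx$. Let $\Theta$ act on row vectors by $(\Theta u)_j=\theta u_j+x\omega_ju_j$. Put $Q=(Q_1,\cdots,Q_m)$, and let $W\in\OO[[x]]$ be the determinant with rows $Q,\Theta Q,\cdots,\Theta^{m-1}Q$. We have
$$\theta^iR=\sum_j(\Theta^iQ)_j\,c_jE_j,$$
and some $c_jE_j$ is a unit of $\Cp[[x]]$. Cramer's rule therefore gives
$$\ord R\leq\ord W\leq\ord\bar W.$$

Let $\kappa$ be the residue field, and let $\Lambda\subset\kappa[[x]]^m$ be the $\kappa[[x]]$-module spanned by all the $\Theta^i\bar Q$, $i\geq0$. It is free of rank at most $m$, and $\Theta$ preserves both $\Lambda$ and $x\Lambda$. The $\kappa$-space $\Lambda/x\Lambda$ is spanned by the iterates of $\bar Q$, hence by the first $m$ of them. By Nakayama's lemma, the rows of $\bar W$ generate $\Lambda$.

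On $\kappa[[x]]$ we have $\theta^p=\theta$. Jacobson's formula shows that $(\theta+b)^p-(\theta+b)$ is multiplication by $b^p+\theta^{p-1}(b)-b$, and for $b=x\bar\omega_j$ this equals $x^p\psi_j$ by \eqref{eq:psi}. Thus $\Lambda$ contains the vectors
$$(\Theta^p-\Theta)^i\bar Q=\bigl((x^p\psi_j)^i\bar Q_j\bigr)_j,\qquad0\leq i<m.$$
Their determinant is $\prod_j\bar Q_j\prod_{i<j}x^p(\psi_j-\psi_i)$, and it is a multiple of $\bar W$.
\end{proof}

Hermite's system $e^{\lambda_1x},\cdots,e^{\lambda_mx}$ is perfect in the sense of Mahler \cite{Ma}. The next result says that, up to a bounded error, this remains true when the $\lambda_jx$ are replaced by arbitrary series of finite type.

\begin{thm}\label{thm:perfect}
Let $\xi_1,\cdots,\xi_r\in\bb{C}$ be distinct. For each $\nu$, let $\alpha_{\nu j}$ and $g_{\nu j}$ $(1\leq j\leq m)$ be power series of finite type in $x-\xi_\nu$. Assume that the $g_{\nu j}$ are nonzero, and that $\alpha_{\nu1},\cdots,\alpha_{\nu m}$ are distinct and vanish at $\xi_\nu$. Then there is a constant $C$ such that
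$$\sum_{\nu=1}^r\ord_{\xi_\nu}\Bigl(\sum_{j=1}^mP_j\,g_{\nu j}\exp\alpha_{\nu j}\Bigr)\leq n_1+\cdots+n_m+C$$
for all $n_j\geq0$ and all $P_j\in\bb{C}[x]$, not all zero, with $\deg P_j\leq n_j$.
\end{thm}

\begin{proof}
By Theorem \ref{thm:cassels} we may assume that all the series have coefficients in $\bb{Z}_p$, and that the $\xi_\nu$ lie in $\bb{Z}_p$ and are distinct modulo $p$. We may also assume that the leading coefficients of the $g_{\nu j}$ and of the $(\alpha_{\nu i}-\alpha_{\nu j})'$, $i\neq j$, are units. Write $P_j=c_j\tilde P_j$, where $\tilde P_j\in\OO[x]$ has nonzero reduction and degree at most $n_j$; if $P_j=0$, take $\tilde P_j=1$.

Apply Proposition \ref{prop:wronskian} at $\xi_\nu$, with $Q_j=\tilde P_jg_{\nu j}$ and $\omega_j=\alpha_{\nu j}'$, and sum over $\nu$. The orders of the reduction of $\tilde P_j$ at the points $\bar\xi_\nu$ add up to at most $n_j$. We obtain the assertion with
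$$C=\sum_{\nu,j}\ord_{\xi_\nu}g_{\nu j}+p\sum_\nu\sum_{i<j}\ord_{\xi_\nu}(\alpha_{\nu i}-\alpha_{\nu j}).\qedhere$$
\end{proof}

For example, if $\alpha\in x\bb{Z}[[x]]$ has an odd linear coefficient, we may take $p=2$, and every partial quotient of $\exp\alpha$ has degree at most two.

\begin{cor}\label{cor:table}
Let $\omega\in\Qb[[x]]$ be algebraic, and suppose that $E=\exp\int\omega$ is transcendental. Then there is a constant $C$ such that
$$\ord(P+QE)\leq\deg P+\deg Q+C$$
for all nonzero $P,Q\in\bb{C}[x]$.
\end{cor}

\begin{proof}
By Eisenstein's theorem and Theorem \ref{thm:cc}, there is a prime at which $\omega$ is integral and $\psi(\omega)\neq0$. Apply Proposition \ref{prop:wronskian} to the pair $0,\omega$, scaling $P$ and $Q$ as above.
\end{proof}

\section{Perturbations of Hermite's system}\label{sec:hermite}
Throughout this Section, $m\geq2$ and $\lambda_1,\cdots,\lambda_m\in\OO$ have distinct reductions. Put $\Phi(z)=\prod_j(z-\lambda_j)$ and $\Delta_j=\Phi'(\lambda_j)\in\OO^\times$. Define series in $\OO[[w]]$ by
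$$\phi_j(w)=\prod_{i\neq j}\Bigl(1+\frac{w}{\lambda_j-\lambda_i}\Bigr),\qquad
\varepsilon_{ij}(w)=\frac{w}{w+\lambda_j-\lambda_i},$$
so that $\varepsilon_{jj}=1$. Let $c_{ijl}(n)$ be the coefficient of $w^l$ in $\varepsilon_{ij}\phi_j^{-n}$. It is a polynomial in $n$ of degree at most $l$, with values in $\OO$ at the integers. For $n\geq1$, define a matrix $\Psi_n$ over $\Cp[1/t]$ by
\begin{equation}\label{eq:Psi}
\Psi_n(t)_{ij}=\Delta_j^{-n}\sum_{l\geq0}c_{ijl}(n)\,l!\binom{n}{l}t^{-l}.
\end{equation}
Finally, let $b_{il}(n)$ be the coefficient of $w^l$ in $(1-\lambda_iw)^{-1}\prod_j(1-\lambda_jw)^{-n}$, again a polynomial in $n$, and let $r_n$ be the column with components
\begin{equation}\label{eq:rn}
r_n(t)_i=\sum_{l\geq0}\frac{b_{il}(n)}{(mn+1)\cdots(mn+l)}\,t^l.
\end{equation}
The first Lemma restates the classical construction of Hermite \cite{H} (see also \cite{Ma}).

\begin{lem}[Hermite]\label{lem:hermite}
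We have
$$t^n\Psi_n(t)\,(e^{\lambda_1t},\cdots,e^{\lambda_mt})^T=\frac{n!}{(mn)!}\,t^{mn}r_n(t),\qquad\det\Psi_n=\prod_j\Delta_j^{-n}.$$
\end{lem}

\begin{proof}
Consider the sum of the finite residues in $z$ of
$$\frac{n!\,e^{tz}}{(z-\lambda_i)\Phi(z)^n},$$
taken coefficientwise in $t$. With $z=\lambda_j+w$ we have $\Phi(z)=w\Delta_j\phi_j(w)$. So the residue at $\lambda_j$ is $n!\,\Delta_j^{-n}e^{\lambda_jt}$ times the coefficient of $w^n$ in $e^{tw}\varepsilon_{ij}\phi_j^{-n}$, that is, $t^n\Psi_n(t)_{ij}e^{\lambda_jt}$. Expansion at infinity shows that the sum is $n!\sum_lb_{il}(n)t^{mn+l}/(mn+l)!$. This is the first identity.

By Cramer's rule it implies that $t^{mn}$ divides $\det(t^n\Psi_n)$. Hence the polynomial $\det\Psi_n\in\Cp[1/t]$ is constant, and we evaluate it at $t=\infty$.
\end{proof}

Now fix $k\geq1$ and a radius $\rho$ with
\begin{equation}\label{eq:rho}
\varpi<\rho^k<1,
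\end{equation}
and let $\ee$ denote the column with components $\exp(\lambda_jx^k)$. The point of \eqref{eq:rho} is that the circle $|x|=\rho$ lies outside the disk of convergence of $\ee$. There the matrices $\Psi_n$ can be interpolated:

\begin{lem}\label{lem:interp}
There is an integer $M\geq1$ with the following property. For each $n_0\geq1$ there is a matrix in $GL_m(\A_\T)$ whose value at every integer $s\geq0$ is $\Psi_{n_0+Ms}(x^k)$.
\end{lem}

\begin{proof}
Choose $h$ with $\varpi^{1-2/p^h}<\rho^k$. Then choose a multiple $M$ of $p^h$ with $|\Delta_j^M-1|<\varpi$ for all $j$, which is possible because the $\Delta_j$ are units. The function $\Delta_j^{-n_0}\exp(-s\log\Delta_j^M)$ is a unit of $\T$ interpolating $\Delta_j^{-n_0-Ms}$.

Next we use Amice's estimate \cite{Am} for binomial coefficients. Among $j$ consecutive integers, at least $\lfloor j/p^r\rfloor$ are divisible by $p^r$. Hence the polynomial $\prod_{0\leq i<j}(n_0-i+Ms)$ is divisible by $p$ to the power $\sum_{r=1}^h\lfloor j/p^r\rfloor$, and
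$$\left\|\binom{n_0+Ms}{j}\right\|\leq p^{\sum_{r>h}\lfloor j/p^r\rfloor}\leq\varpi^{-j/p^h}.$$
The polynomial $\gamma_l(n)=c_{ijl}(n)\,l!\binom{n}{l}$ has degree at most $2l$, and its values at the integers lie in $l!\,\OO$. It is therefore a combination of $\binom{n}{0},\cdots,\binom{n}{2l}$ with coefficients in $l!\,\OO$, so that
$$\|\gamma_l(n_0+Ms)\|\leq|l!|\,\varpi^{-2l/p^h}.$$
By the choice of $h$, the right side times $\rho^{-kl}$ tends to zero. Thus \eqref{eq:Psi}, with $t=x^k$ and $n=n_0+Ms$, converges in $\A_\T$.

By Lemma \ref{lem:hermite}, the determinant of the resulting matrix agrees with a unit of $\T$ at all integers $s\geq0$. By Strassman's theorem it equals this unit.
\end{proof}

For $G\in GL_m(\A^+[1/x])$ and integers $N,L$, set
$$h_G(N,L)=\dim\{u\in\Cp[1/x]^m\ |\ \ord(uG)\geq-N,\ \ord(uG\ee)\geq L\}.$$
This is finite, since the first condition bounds the degree of $u$ in $1/x$.

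\begin{thm}\label{thm:local}
Assume \eqref{eq:rho}, and let $G\in GL_m(\A^+[1/x])$. Then the following hold:
\begin{enumerate}
\item For each $\ell\in\bb{Z}$, the sequence $h_G(N,(m-1)N+\ell)$, $N\geq0$, is eventually periodic.
\item For all large $\ell$, this sequence is identically zero. In particular, the components of $G\ee$ are linearly independent over $\Cp(x)$.
\end{enumerate}
\end{thm}

\begin{proof}
Fix $\ell$, and fix an integer $i\geq0$ for which $q=mi+\ell\geq0$. We consider the integers $N=kn+i$, $n\geq1$. As $i$ runs through $k$ consecutive values these cover all large $N$, so it suffices to prove eventual periodicity in $n$.

The rows $Q\in\Cp[[x]]^m$ with $\ord(Q\ee)\geq kmn$ form a free submodule of colength $kmn$. By Lemma \ref{lem:hermite}, the rows of $x^{kn}\Psi_n(x^k)$ lie in this submodule and have a determinant of order $kmn$. They are therefore a basis of it.

The conditions on $u$ say that $Q=x^NuG$ is a vector of power series with
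$$\ord(Q\ee)\geq mN+\ell=kmn+q.$$
Expressing $Q$ in the above basis and using Lemma \ref{lem:hermite} again, we see that they are equivalent to
\begin{equation}\label{eq:uv}
u=x^{-i}v\,\Psi_n(x^k)G^{-1},\qquad v\in\Cp[[x]]^m,\qquad\ord\bigl(v\,r_n(x^k)\bigr)\geq q.
\end{equation}
Put $B_n=x^{-i-1}\Psi_n(x^k)G^{-1}\in GL_m(\A^+[1/x])$, so that $u=xvB_n$. If $u\in\Cp[1/x]^m$, then the power series $v=x^{-1}uB_n^{-1}$ lies in $(\A^+)^m$, and $\pi_+(vB_n)=0$. Conversely, if $v\in(\A^+)^m$ and $\pi_+(vB_n)=0$, then $u=xvB_n$ lies in $\A^+[1/x]^m$ and has no positive powers of $x$, so $u\in\Cp[1/x]^m$. Hence
$$h_G(N,(m-1)N+\ell)=\dim\{v\in(\A^+)^m\ |\ \pi_+(vB_n)=0,\ \ord(v\,r_n(x^k))\geq q\}.$$
By \eqref{eq:rn}, after multiplication by $(mn+1)\cdots(mn+q)$ the last condition consists of $q$ linear equations in finitely many Taylor coefficients of $v$, with coefficients polynomial in $n$. On each progression $n=n_0+Ms$, Lemma \ref{lem:interp} thus puts us in the situation of Lemma \ref{lem:toeplitz}, and the dimension is constant for large $s$. This proves part one.

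In particular there is a bound $h_G(N,(m-1)N)\leq J$ valid for all $N\geq0$. Suppose that $\ell\geq mJ$, and that some $u\neq0$ is counted by $h_G(N,(m-1)N+\ell)$. Then the $J+1$ independent vectors $u,x^{-1}u,\cdots,x^{-J}u$ are counted by $h_G(N+J,(m-1)(N+J))$, a contradiction. This proves part two.
\end{proof}

\begin{cor}\label{cor:local}
Assume \eqref{eq:rho}, and put $y=G\ee$.
\begin{enumerate}
\item If $G\in GL_m(\A^+)$, then $\delta_y$ is finite and eventually periodic.
\item If $m=2$ and $G\in GL_2(\A^+[1/x])$, then $f=y_2/y_1$ is irrational, and the degrees of its partial quotients are eventually periodic.
\end{enumerate}
\end{cor}

\begin{proof}
In part one we have $\ord(uG)=\ord u$. Setting $u=x^{1-n}(P_1,\cdots,P_m)$, we find that $\delta_y(n)\geq\delta$ if and only if $h_G(n-1,(m-1)n+\delta)>0$. By Theorem \ref{thm:local}, this never happens for large $\delta$, and for each remaining $\delta\geq0$ it happens on an eventually periodic set of $n$.

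In part two, $f$ is defined and irrational by Theorem \ref{thm:local}. For $u=(u_1,u_2)$, put $R=u_1+u_2f$. Then
$$uG\ee=y_1R,\qquad uG=u_2\cdot(-f,1)G+R\cdot(1,0)G.$$
Let $\sigma=\ord((-f,1)G)$. If $n$ is large and $\ord R\geq n+1$, then the last summand has order at least $1-n+\sigma$. So in this case $\ord u_2\geq1-n$ if and only if $\ord(uG)\geq1-n+\sigma$. By Lemma \ref{lem:normal}, a large $n$ is a normal index exactly when
$$h_G(n-1-\sigma,\ n+1+\ord y_1)=0.$$
The normal indices therefore form an eventually periodic set. This set is infinite, so its successive differences are eventually periodic.
\end{proof}

\section{Rank one}\label{sec:rank1}
To apply Corollary \ref{cor:local}, we must recognize $\exp\int\omega$ as a perturbation of $\exp(\lambda x^k)$. We take
\begin{equation}\label{eq:rhok}
\rho=p^{-\tau},\qquad\tau=\frac{2}{(2k+1)(p-1)},
\end{equation}
so that $\rho^{k+1}<\varpi<\rho^k$. The next Lemma uses the Artin--Hasse exponential, in the manner familiar from Dwork's theory.

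\begin{lem}\label{lem:rank1}
Let $O$ be the ring of integers of a finite unramified extension of $\bb{Q}_p$, and suppose $p>2k$. Let $\omega\in O[[x]]$ satisfy
$$\psi(\omega)\equiv\mu x^{p(k-1)}\pmod{x^{pk}}$$
for a constant $\mu$, and choose $\lambda\in O$ with $(k\bar\lambda)^p=\mu$. Then $\exp\int\omega=g\exp(\lambda x^k)$, where $g$ is a unit of $\A^+$ for the radius \eqref{eq:rhok}.
\end{lem}

\begin{proof}
Write $\omega-k\lambda x^{k-1}=\sum\beta_jx^{j-1}$, so that $g=\exp\sum\beta_jx^j/j$. The $p$-curvature of this difference vanishes modulo $x^{pk}$. By \eqref{eq:psi}, $\beta_{jp}\equiv\beta_j^p\pmod{p}$ for $j\leq k$. Recall that
$${\rm AH}(z)=\exp\sum_{r\geq0}z^{p^r}/p^r\in1+z\bb{Z}_p[[z]].$$
Since $k<p$, the product $\prod_{j\leq k}{\rm AH}(\beta_jx^j)^{1/j}$ is a unit of $O[[x]]$. Dividing $g$ by it leaves $\exp\sum\gamma_lx^l/l$, where $\gamma_l\in O$, $\gamma_l=0$ for $l\leq k$, and $\gamma_{jp}\in pO$ for $j\leq k$.

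The norms of the terms $\gamma_lx^l/l$ tend to zero, so it suffices to show that each is less than $\varpi$. Let $l>k$, and let $p^r$ be the exact power of $p$ dividing $l$. If $r=0$, or if $l=jp$ with $j\leq k$, then the norm is at most $\rho^{k+1}<\varpi$. If $r=1$ and $l\geq(k+1)p$, it is at most $p\rho^{(k+1)p}<p\varpi^p=\varpi$. If $r\geq2$, then $p^{r-1}/r\geq p/2\geq k+\frac12$, whence
$$l\tau-r\geq p^r\tau-r\geq\frac{rp}{p-1}-r>\frac{1}{p-1}.$$
The norm is at most $p^{r-l\tau}$, which is again less than $\varpi$.
\end{proof}

We can now prove the main result.
\begin{thm}\label{thm:main}
Let $a,b,c,d$ be Laurent series with $ad-bc\neq0$, and suppose that one of the following holds:
\begin{enumerate}
\item $E=\exp\alpha$, where $\alpha\in x\bb{C}[[x]]$ is nonzero, and $\alpha,a,b,c,d$ are of finite type.
\item $E\in\Qb((x))$ is transcendental over $\Qb(x)$, and $E'/E,a,b,c,d\in\Qb((x))$ are algebraic over $\Qb(x)$.
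\end{enumerate}
Then $f=(aE+b)/(cE+d)$ is an irrational Laurent series, and the degrees of its partial quotients are eventually periodic. In particular, they are bounded.
\end{thm}

\begin{proof}
In each case we shall find a $p$-adic embedding for which $a,b,c,d$ have integral coefficients, the leading coefficient of $ad-bc$ is a unit, and
\begin{equation}\label{eq:Eg}
E=g\exp(\lambda x^k),\qquad\lambda\in\OO^\times,\quad g\in(\A^+)^\times,
\end{equation}
with the radius \eqref{eq:rhok}. Granting this, $ad-bc$ is a unit of $\A^+[1/x]$, so that
$$G=\begin{pmatrix}d&cg\\b&ag\end{pmatrix}\in GL_2(\A^+[1/x]).$$
With $(\lambda_1,\lambda_2)=(0,\lambda)$ we have $G\ee=(cE+d,aE+b)^T$, and part two of Corollary \ref{cor:local} gives the result.

In case one, write $\alpha=\lambda x^k+\cdots$ with $\lambda\neq0$. By Theorem \ref{thm:cassels} we can make all five series $p$-integral, with $\lambda$ and the leading coefficient of $ad-bc$ units. Then $\|\alpha-\lambda x^k\|\leq\rho^{k+1}<\varpi$, which gives \eqref{eq:Eg}.

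In case two, we absorb the leading monomial of $E$ into $a$ and $c$, and so assume that $E=\exp\int\omega$ with $\omega$ an algebraic power series. All the series are defined over a number field $F$. Let $X$ be the curve with function field $F(x,\omega)$. The inclusion of this field in $F((x))$ defines a point of $X$ at which $x$ is a local parameter. For almost all $\fp$ this remains true after reduction, and Taylor expansion commutes with reduction.

By Theorem \ref{thm:cc}, $\psi(\omega)\neq0$ for infinitely many $\fp$. For these, \eqref{eq:psi} shows that $\ord\psi(\omega)=p(k-1)$ for some $k=k(\fp)\geq1$. Apply Lemma \ref{lem:degree} to $A=\diag(0,\omega)$, for which the discriminant is $\psi(\omega)^2$. We find that $k(\fp)$ is bounded. We may therefore choose such a $\fp$, unramified over $\bb{Q}$, with $p>2k$ and with all the required integrality properties. Lemma \ref{lem:rank1} now gives \eqref{eq:Eg}.
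\end{proof}

Thus $\tan\alpha$ has eventually periodic degrees for every nonzero algebraic $\alpha\in x\bb{C}[[x]]$. So does $u^\vartheta+b$, for algebraic series $u\in1+x\Qb[[x]]$, $u\neq1$, and $b\in\Qb((x))$, and any irrational algebraic number $\vartheta$. The proof of case one also applies to several exponentials:

\begin{cor}
Let $\alpha_j=\lambda_jx^k+O(x^{k+1})$, $1\leq j\leq m$, be of finite type, where $m\geq2$, $k\geq1$ and the $\lambda_j$ are distinct. Let $U\in GL_m(\bb{C}[[x]])$ have entries of finite type. Then the defect of $U(\exp\alpha_1,\cdots,\exp\alpha_m)^T$ is finite and eventually periodic.
\end{cor}

\begin{proof}
Use Theorem \ref{thm:cassels} to make all the series $p$-integral, with $\det U(0)$ and the $\lambda_i-\lambda_j$ units. Then apply part one of Corollary \ref{cor:local} to $G=U\diag(\exp(\alpha_j-\lambda_jx^k))$.
\end{proof}

\section{Higher rank}\label{sec:higher}
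A system which is irreducible over the function field may still split into equations of rank one on a $p$-adic disk. Decompositions of this kind go back to Dwork and Robba \cite{DR}; the case we need has a short proof.

\begin{lem}\label{lem:split}
Let $p\geq3$, let $O$ be as in Lemma \ref{lem:rank1}, and let $A\in M_m(O[[x]])$. Suppose that the value at $x=0$ of the $p$-curvature of $A$ has distinct eigenvalues. Then $y'=Ay$ has a fundamental matrix
$$G\diag(e^{\lambda_1x},\cdots,e^{\lambda_mx}),$$
where the $\lambda_j\in\OO$ have distinct reductions, and $G\in GL_m(\A^+)$ for the radius \eqref{eq:rhok} with $k=1$.
\end{lem}

\begin{proof}
After an unramified extension, the eigenvalues lie in the residue field $\kappa$ of $O$. By Hensel's lemma, $\kappa[[x]]^m$ is a direct sum of eigenlines of $\psi$, with eigenvalues $\psi_j\in\kappa[[x]]$ whose constant terms are distinct. By Lemma \ref{lem:eigen} these lines are stable under $\nabla$. Let the rows of $U\in GL_m(O[[x]])$ lift generators of them. Replacing $y$ by $Uy$, we may assume that $A$ is diagonal modulo $p$, and that its diagonal entries $\omega_j$ satisfy $\psi(\omega_j)=\psi_j$.

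Suppose that the off-diagonal part of $A$ is $p^rC$, with $C$ integral and $r\geq1$. Replacing $y$ by $(I+p^rY)y$ changes the entry $\bar C_{ij}$, $i\neq j$, to
$$\bar C_{ij}+\bar Y_{ij}'+(\bar\omega_j-\bar\omega_i)\bar Y_{ij}.$$
The operator $d/dx+\bar\omega_j-\bar\omega_i$ is bijective on $\kappa[[x]]$, because its $p^{th}$ power is multiplication by the unit $\psi_j-\psi_i$. So $Y$ can be chosen to make $A$ diagonal modulo $p^{r+1}$. The product of these transformations converges in $GL_m(O[[x]])$, and makes $A$ diagonal without changing its reduction.

Now apply Lemma \ref{lem:rank1}, with $k=1$, to each diagonal entry. The resulting $\lambda_j$ satisfy $\bar\lambda_j^p=\psi_j(0)$, so their reductions are distinct.
\end{proof}

Let $X$ be a smooth projective connected curve over $\Qb$, let $x\in\Qb(X)$ be nonconstant, and let $A\in M_m(\Qb(X))$, $m\geq2$.

\begin{defn}
The system $dy/dx=Ay$ is \textbf{separable} if $\psi_\fp$ has $m$ distinct eigenvalues for infinitely many primes $\fp$ of a number field of definition.
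\end{defn}

This can often be read off from one singularity. Suppose that in a local parameter $t$ the system reads $dy/dt=t^{-r}(A_0+O(t))y$, where $r\geq2$ and $A_0$ has distinct eigenvalues. Then its $p$-curvature with respect to $t$ is $t^{-rp}(A_0^p+O(t))$. Passing from $t$ to $x$ multiplies this by a scalar, so the system is separable.

\begin{thm}\label{thm:systems}
Suppose $dy/dx=Ay$ is separable. Then for all but finitely many $z\in X(\Qb)$ the following holds. In the $m$-dimensional space of solutions in $\bb{C}[[x-x(z)]]^m$ there are $m$ hyperplanes, such that every solution $y$ outside their union has finite, eventually periodic defect. If $m=2$, then for these solutions the degrees of the partial quotients of $y_2/y_1$ are eventually periodic as well.
\end{thm}

\begin{proof}
Discard the poles of $A$, and the poles and ramification points of $x$. Call a remaining point $z$ \emph{good} if there is an odd prime $\fp$ of a number field of definition, unramified over $\bb{Q}$, such that the expansion of $A$ at $z$ is $\fp$-integral and the constant term of its $p$-curvature has distinct eigenvalues.

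Let $D$ be the constant of Lemma \ref{lem:degree}, which does not change when the number field is enlarged. Take any $D+1$ distinct remaining points, and enlarge the field so that they are rational. For almost all $\fp$ they have distinct reductions, and the expansions of $A$ at them are integral and compatible with reduction. By separability we may choose such a $\fp$, odd and unramified, for which the discriminant of $\psi_\fp$ is nonzero. This discriminant has at most $D$ distinct zeros, so one of our points is good. Hence at most $D$ of the remaining points are not good.

At a good point, Lemma \ref{lem:split} writes each solution as $y=G\diag(c_1,\cdots,c_m)\ee$, with $k=1$ and with $x-x(z)$ as the variable. The $c_j$ are coordinates on the solution space. If none of them vanishes, then $G\diag(c_1,\cdots,c_m)\in GL_m(\A^+)$, and Corollary \ref{cor:local} applies.
\end{proof}

When $X$ is the $x$-line, boundedness of the defect is Shidlovskii's lemma, and what Theorem \ref{thm:systems} adds is that the error term is eventually periodic.

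\begin{cor}\label{cor:riccati}
Let $a,b,c\in\Qb(X)$, and suppose that the system
$$\frac{dy}{dx}=\begin{pmatrix}-b/2&-c\\a&b/2\end{pmatrix}y$$
has an irregular singularity or an irrational exponent. Then at all but finitely many $z\in X(\Qb)$, all but at most two of the Laurent series solutions of
$$\frac{df}{dx}=a+bf+cf^2$$
are irrational, with partial quotients of eventually periodic degrees.
\end{cor}

\begin{proof}
By Theorem \ref{thm:katz}, $\psi_\fp$ is non-nilpotent for infinitely many $\fp$. It has trace zero, so for odd $p$ its eigenvalues are then distinct, and the system is separable. At an ordinary point, the solutions of the Riccati equation are the quotients $y_2/y_1$, one for each line of solutions with $y_1\neq0$. Now apply Theorem \ref{thm:systems}.
\end{proof}

\appendix
\section{Exceptional solutions}
We close with examples which show what can be expected of the above results. First, the periods need not be trivial. Lambert's continued fraction for the hyperbolic tangent gives
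$$x\tanh(x^2)=[0;\ x^{-3},\ 3x^{-1},\ 5x^{-3},\ 7x^{-1},\ \cdots].$$
This series falls under Theorem \ref{thm:main} with $E=\exp(2x^2)$, and its degrees alternate between three and one.

Second, the arithmetic hypothesis on $\alpha$ in Theorems \ref{thm:perfect} and \ref{thm:main} cannot be replaced by convergence. The truncations of $\beta=\sum_{j\geq1}x^{j!}$ show that $\beta$, and hence $1+\beta$, has partial quotients of unbounded degree. Yet $1+\beta$ is the exponential of a convergent series with rational coefficients.

Finally, for any power series $\beta$ of finite type, consider the equation
$$f'=f+\beta'-\beta,$$
whose solutions are $f_c=\beta+ce^x$. Case one of Theorem \ref{thm:main} applies to $f_c$ whenever $c\neq0$, while $f_0=\beta$ is arbitrary. If $\beta$ is algebraic over $\Qb(x)$, then the equation has an irregular singularity above $x=\infty$, so it falls under Corollary \ref{cor:riccati}. Thus a treatment of the exceptional solutions in that Corollary would have to address Zannier's question for algebraic functions. Taking instead the lacunary series above, we obtain the

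\begin{prop}
There is a first order linear equation with coefficients in $\bb{Z}[[x]]$, with solutions $\{f_c\ |\ c\in\bb{C}\}$, which has the following properties:
\begin{enumerate}
\item For $c\neq0$, the degrees of the partial quotients of $f_c$ are eventually periodic.
\item The degrees of the partial quotients of $f_0$ are unbounded.
\end{enumerate}\qed
\end{prop}

\end{document}
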